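\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{assumps}[theorem]{Assumptions}
\newtheorem{subsec}[theorem]{}

\newcommand{\K}{\mathbb K}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fh}{\mathfrak h}
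\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\prim}{prim}
\DeclareMathOperator{\Pspec}{P.spec}
\DeclareMathOperator{\Pprim}{P.prim}
\DeclareMathOperator{\Fract}{Fract}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\res}{res}

\begin{document}

\title{Prime spectra of quantized Poisson cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a graded Poisson algebra with an action of a torus $H$. Conditions on $R$ alone are given which control the prime spectrum of every $H$-equivariant quantization $A$ of $R$. If each $H$-stable Poisson prime of $R$ is attracting in the normal directions, then the $H$-primes of $A$ are completely prime and form the same poset as the $H$-stable Poisson primes of $R$. If, in addition, there are finitely many $H$-orbits of symplectic leaves, with normal Cohen--Macaulay closures, then $A$ satisfies the Brown--Goodearl conjecture, and the strata of $\spec A$ are glued along toric varieties computed from $R$. Goodearl's conjectured homeomorphism between $\spec A$ and the Poisson prime spectrum follows whenever two explicit obstructions vanish. The conditions on $R$ are verified for Schubert cells, for cones over full flag varieties, and for toric and elliptic examples.
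\end{abstract}

\maketitle

\section{Introduction}

The orbit method predicts that the prime ideals of a generic quantum algebra $A$ are governed by the Poisson geometry of its semiclassical limit $R$. When a torus $H$ acts, the prediction has two layers. The $H$-primes of $A$ should match the $H$-orbits of symplectic leaves, and the strata of $\spec A$ should fit together as their Poisson counterparts do. Brown and Goodearl \cite[Conjecture 3.11]{BG15} proposed a formula for the gluing, and Goodearl \cite{Good10} conjectured that $\spec A$ is homeomorphic to the Poisson prime spectrum of $R$.

The first layer is known for many families, among them quantum matrices \cite{GLL}, quantum Schubert cells \cite{MC, Yak10} and quantum flag varieties \cite{Yak10b}. In each case the two sides are classified separately, using quantum groups or a presentation by Ore extensions, and the answers are seen to agree. As for the second layer, the homeomorphism is known for quantum affine spaces \cite{GL} and for quantum $SL_3$ \cite{Fry}. The gluing formula was checked for $GL_2$, $SL_3$ and $2\times2$ matrices in \cite{BG15}, and Fryer and Yakimov \cite{FY} put its ingredients in explicit form for quantum groups and quantum Schubert cells. Candidates for the homeomorphism in those families appear in \cite{Yak14, LY}.

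Here we treat both layers for an \emph{arbitrary} equivariant quantization, under hypotheses which concern only $R$. The main hypothesis is that each $H$-stable Poisson prime $\fp$ is \emph{attracting}. This means that some combination of Hamiltonian vector fields and vector fields from $H$ vanishes along $V(\fp)$ and has positive eigenvalues on the generic conormal space.

Our first result, Theorem \ref{Hprimes}, is that the poset of $H$-primes of $A$ is then isomorphic to the poset of $H$-stable Poisson primes of $R$. Corresponding factor rings are domains of the same dimension, and the quantum factor is a flat deformation of the classical one whenever the latter is normal. Without the attracting condition the bijection can fail, even for a polynomial ring in three variables (Example \ref{weyl}).

Our second result, Theorem \ref{glue}, proves the Brown--Goodearl conjecture for every such $A$, provided there are finitely many $H$-orbits of leaves and their closures are normal and Cohen--Macaulay. The algebras in the conjecture are affine monoid algebras, cut out by orders of vanishing of rational Casimir functions. The Poisson spectrum obeys the same formula, and so the two spectra can differ in only two ways: a Casimir may fail to lift to a central element, or the scalars in the gluing maps may be deformed. When neither happens, the spectra are homeomorphic (Theorem \ref{homeo}). The first obstruction can occur, and we do not determine when the second vanishes. All the results are for graded algebras over a formal parameter, which includes the case of transcendental $q$.

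Relating primes to leaves through the transverse structure is familiar from the theory of filtered quantizations; see Losev \cite{Los}. The mechanism used here is a comparison of eigenvalues. The obstructions to lifting an ideal are subquotients of $R$, so their eigenvalues are nonnegative, whereas a pole has a negative eigenvalue. The flatness statement which results is an analog of Hironaka's lemma on normal fibers. For the gluing we quantize an iterated residue, whose independence of choices is a form of Parshin's reciprocity law. The volume form involved is dual to the torus Pfaffian used by Lu and her collaborators in Poisson geometry.
\medskip

The field $k$ is algebraically closed of characteristic zero. We put $F = k((\hbar))$, and $\K = \bigcup_m k((\hbar^{1/m}))$ is its algebraic closure.

\section{Attracting Poisson primes}

This section is commutative. We state the hypotheses and prove the splitting lemma that drives the lifting of ideals.

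\begin{definition}
A \emph{Poisson cone} is a finitely generated commutative Poisson $k$-algebra $R$, with a rational action of a torus $H$ by Poisson automorphisms, such that some one-parameter subgroup of $H$ makes $R$ a connected $\mathbb N$-graded algebra. Unless stated otherwise, ``graded'' refers to the grading by the character group $X(H)$.

Let $\fh$ be the Lie algebra of $H$, and let $\fd$ be the space of derivations of $R$ spanned by $\fh$ and the $\{a,-\}$ for $a\in R$. An ideal, or the subvariety it defines, is \emph{invariant} if it is stable under $\fd$; equivalently, the ideal is graded and Poisson. Primes minimal over an invariant ideal are invariant. We write $\kappa(\fp) = \Fract R/\fp$.

Put $\cL = \Omega_{R/k}\oplus (R\otimes\fh)$. This is a Lie--Rinehart algebra over $R$, with anchor and bracket determined by
\[
\rho(da)=\{a,-\},\quad \rho(\theta)=\theta,\quad [da,db]=d\{a,b\},\quad [\theta,da]=d(\theta a),\quad [\theta,\theta']=0
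\]
for $a,b\in R$ and $\theta,\theta'\in\fh$. An \emph{$\cL$-module} is an $R$-module with a Lie action of $\cL$ satisfying $(r\eta)m=r(\eta m)$ and $\eta(rm)=\rho(\eta)(r)m+r\,\eta m$. This is the same as a Poisson module with a compatible action of $\fh$. These structures extend to localizations.
\end{definition}

\begin{definition}
An invariant prime $\fp$ is \emph{attracting} if there is $\xi\in\cL_\fp$ such that $\rho(\xi)(R_\fp)\subseteq \fp R_\fp$, and such that all eigenvalues of the resulting $\kappa(\fp)$-linear endomorphism of $\fp R_\fp/\fp^2R_\fp$ are positive rational numbers. We fix one such element and call it $\xi_\fp$.
\end{definition}

\begin{assumps}\label{ass}
We consider the following conditions, each imposed on every invariant prime $\fp$ of a Poisson cone $R$.
\begin{enumerate}
\item $\fp$ is attracting.
\item $\fd$ spans the space of $k$-derivations of $\kappa(\fp)$ over $\kappa(\fp)$.
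\item $R/\fp$ is normal and Cohen--Macaulay.
\end{enumerate}
They pass to $R/\fp$ for any invariant prime $\fp$. Only (1) is used in Section \ref{secH}.
\end{assumps}

\begin{obs}\label{finite}
Assume (2), and let $Y=\spec R/\fp$. On a dense open set, $Y$ is smooth and $\fd$ spans its tangent spaces. No proper invariant subvariety meets this set, since $\fd$ is tangent to such a subvariety. The closure of the union of all proper invariant subvarieties is therefore proper and invariant. By noetherian induction, $R$ has finitely many invariant primes. Condition (2) is the algebraic form of the requirement that there be finitely many $H$-orbits of symplectic leaves. It also implies that an element of $\kappa(\fp)$ killed by $\fd$ lies in $k$.
\end{obs}

\begin{definition}\label{weights}
Let $\fp$ be attracting, and let $M$ be an $\cL$-module with $M_\fp$ finitely generated over $R_\fp$. On any $\cL$-subquotient of $M_\fp$ killed by $\fp$, the element $\xi_\fp$ acts $\kappa(\fp)$-linearly. The eigenvalues which occur in this way are the \emph{weights of $M$ at $\fp$}. Weights of a subquotient of $M$ are weights of $M$.

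By the Artin--Rees lemma, every weight occurs in some $\fp^iM_\fp/\fp^{i+1}M_\fp$. That space is a quotient of $(\fp R_\fp/\fp^2R_\fp)^{\otimes i}\otimes M_\fp/\fp M_\fp$. Thus, if the eigenvalues on $M_\fp/\fp M_\fp$ are rational and $\ge w$, then the weights of $M$ are rational and $\ge w$, and those of $\fp M$ are $>w$. In particular,
\begin{equation}\label{pos}
\text{all weights of the ideal $\fp$ at $\fp$ are positive.}
\end{equation}
The module $\kappa(\fp)$ has weight $0$.
\end{definition}

\begin{lemma}\label{adxi}
Let $\fp$ be attracting, and put $\kappa=\kappa(\fp)$ and $\xi=\xi_\fp$. The eigenvalues of $\ad\xi$ on the Lie--Rinehart algebra $\kappa\otimes_R\cL$ are nonnegative rational numbers.
\end{lemma}

\begin{proof}
The anchor of $\xi$ is zero on $\kappa$, so $\ad\xi$ is $\kappa$-linear. The conormal sequence
\[
\fp R_\fp/\fp^2R_\fp\xrightarrow{\ d\ }\kappa\otimes_R\cL\longrightarrow \cL':=\Omega_{\kappa/k}\oplus(\kappa\otimes\fh)\longrightarrow0
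\]
is exact and compatible with $\xi$. It therefore suffices to show that $\ad\xi$ is nilpotent on $\cL'$.

In $\cL'$, write $\xi=\beta+\sum_j s_j\theta_j$ with $\beta\in\Omega_{\kappa/k}$, $s_j\in\kappa$ and $\theta_j\in\fh$. The image of $\ad\xi$ lies in $\ker\rho$. The $\fh$-component of a bracket is obtained by applying the anchor of each factor to the $\fh$-coefficients of the other. Hence the image of $(\ad\xi)^2$ consists of $1$-forms $\alpha$ with $\rho(\alpha)=0$. For such $\alpha$, with $L$ denoting Lie derivative,
\begin{equation}\label{brk}
[\xi,\alpha]=L_{\rho(\beta)}\alpha+\sum_js_jL_{\theta_j}\alpha=-\sum_j\alpha(\theta_j)\,ds_j,
\end{equation}
because $L_{\rho(\xi)}\alpha=0$. For $\theta\in\fh$ we have
\[
0=[\theta,\rho(\xi)]=\rho(L_\theta\beta)+\sum_j\theta(s_j)\theta_j .
\]
By skew symmetry, $\alpha$ vanishes on $\rho(\Omega_{\kappa/k})$, so $\sum_j\theta(s_j)\alpha(\theta_j)=0$. Thus the form $[\xi,\alpha]$ vanishes on $\fh$. Applying \eqref{brk} to this form gives $[\xi,[\xi,\alpha]]=0$. Therefore $(\ad\xi)^4=0$ on $\cL'$.
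\end{proof}

\begin{lemma}\label{split}
If $\fp$ is attracting, then every exact sequence
\[
0\longrightarrow\kappa(\fp)\longrightarrow N\longrightarrow\fp R_\fp\longrightarrow0
\]
of $\cL_\fp$-modules splits.
\end{lemma}

\begin{proof}
Keep the notation of Lemma \ref{adxi}. The weights of $N$ are nonnegative, so those of $\fp N$ are positive, and $\kappa\cap\fp N=0$. It is enough to find an $\cL$-linear retraction of $E=N/\fp N$ onto $\kappa$.

Since $\xi$ is zero on $\kappa$ and invertible on $E/\kappa$, there is a $\kappa$-linear projection $e$ of $E$ onto $\kappa$ which commutes with $\xi$. For $\eta\in\kappa\otimes\cL$, put $c(\eta)=\eta e-e\eta$. This lies in $\Hom_\kappa(E/\kappa,\kappa)$ and depends $\kappa$-linearly on $\eta$. The Jacobi identity gives
\[
c([\xi,\eta])=[\xi,c(\eta)]=-c(\eta)\xi .
\]
If $(\ad\xi-w)^n\eta=0$ with $w\in\QQ_{\ge0}$, then $c(\eta)(\xi+w)^n=0$. Since $\xi+w$ is invertible on $E/\kappa$, it follows that $c(\eta)=0$. By Lemma \ref{adxi} these $\eta$ span $\kappa\otimes\cL$. Hence $e$ is $\cL$-linear.
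\end{proof}

\section{$H$-primes}\label{secH}

In this section $R$ is a Poisson cone satisfying Assumption \ref{ass}(1). We first quantize an invariant subvariety at its generic point, and then show that the resulting ideal has the expected size.

\begin{definition}
A \emph{quantization} of $R$ is an $X(H)$-graded $k[[\hbar]]$-algebra $\cA$, whose homogeneous components are free of finite rank, with an identification $\cA/\hbar\cA=R$ of graded algebras under which $\hbar^{-1}[a,b]$ reduces to $\{\ov a,\ov b\}$. Bars denote reduction modulo $\hbar$. Put
\[
A_F=F\otimes_{k[[\hbar]]}\cA,\qquad A=\K\otimes_{k[[\hbar]]}\cA .
\]
The $\K$-torus obtained from $H$, also denoted $H$, acts rationally on $A$. The $H$-primes of $A$ are its graded prime ideals.

An ideal $\cI$ of $\cA$ is \emph{saturated} if $\cA/\cI$ has no $\hbar$-torsion. If $\cI$ is graded and saturated, then $\ov\cI=\cI/\hbar\cI$ is an invariant ideal of $R$.
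\end{definition}

\begin{obs}\label{basic}
Intersect an $\mathbb N$-graded one-sided ideal of $A$ with the span of $\cA$ over the valuation ring of $\K$, and reduce. The result is an ideal of $R$ with the same Hilbert function. Hence $A$ is noetherian, and so is $A_F$. Likewise $\GK(A_F/F\cI)=\dim R/\ov\cI$ for graded saturated $\cI$.

The derivations $\delta_a=\hbar^{-1}[a,-]$, for $a\in\cA$, and the derivations $\theta\in\fh$ act on $\cA$. We call them the \emph{operators}, and ``stable'' will mean stable under them.

Let $\fp$ be any prime of $R$. The elements of $\cA_n=\cA/\hbar^n\cA$ whose reductions lie outside $\fp$ are ad-nilpotent, so they form a denominator set. The localization $\cA_{n,\fp}$ is local and free over $k[\hbar]/(\hbar^n)$, and its reduction is $R_\fp$. The operators extend to it.

We have $\delta_{\hbar a}=\hbar\delta_a$ and $\delta_{ab}(x)=a\delta_b(x)+\delta_a(x)b$. Consequently, any stable subquotient of $\cA$ or of $\cA_{n,\fp}$ which is killed by $\hbar$ is an $\cL$-module, with $d\ov a$ acting by $\delta_a$.
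\end{obs}

\begin{proposition}\label{local}
Let $\fp$ be an invariant prime. There are stable ideals $I_n$ of $\cA_{n,\fp}$, for $n\ge1$, such that $I_{n+1}$ maps onto $I_n$ and $B_n=\cA_{n,\fp}/I_n$ is free over $k[\hbar]/(\hbar^n)$ with reduction $\kappa(\fp)$.
\end{proposition}

\begin{proof}
Take $I_1=\fp R_\fp$, and suppose that $I_n$ is given. Let $S=\cA_{n+1,\fp}$, with maximal ideal $\fm$, and let $I$ be the preimage of $I_n$ in $S$. Freeness of $B_n$ gives $I_n/\hbar I_n\cong\fp R_\fp$ and $I\cap\hbar^{n-1}S=\hbar^{n-1}\fm$. The second equality implies $\hbar I\cap\hbar^nS=\hbar^n\fm$. We obtain an exact sequence of $\cL_\fp$-modules
\[
0\longrightarrow \hbar^nS/\hbar^n\fm\longrightarrow I/\hbar I\longrightarrow\fp R_\fp\longrightarrow0,
\]
whose first term is $\kappa(\fp)$.

By Lemma \ref{split}, the first term has a complement. Let $I_{n+1}\subseteq I$ be its preimage. This is a stable left ideal, and it is two-sided because $[S,I]\subseteq\hbar I$. Moreover, $I_{n+1}+\hbar^nS=I$ and $I_{n+1}\cap\hbar^nS=\hbar^n\fm$. Thus $B_{n+1}/\hbar^nB_{n+1}=B_n$ and $\hbar^nB_{n+1}\cong\kappa(\fp)$, as required.
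\end{proof}

Set $\cB_\fp=\varprojlim B_n$. This ring is $\hbar$-adically complete and $\hbar$-torsionfree, with reduction $\kappa(\fp)$. Each of its nonzero elements is a unit times a power of $\hbar$, so $\cB_\fp[\hbar^{-1}]$ is a division ring. The natural homomorphism $\varphi_\fp:\cA\to\cB_\fp$ commutes with the operators. Put
\[
\cJ_\fp=\ker\varphi_\fp,\qquad J_\fp=\K\cJ_\fp\subseteq A .
\]
The ideal $\cJ_\fp$ is saturated, and it is graded because it is $\fh$-stable.

\begin{lemma}\label{incl}
A graded saturated ideal $\cI$ of $\cA$ is contained in $\cJ_\fp$ if and only if $\ov\cI\subseteq\fp$.
\end{lemma}

\begin{proof}
Necessity is clear. Suppose that $\ov\cI\subseteq\fp$ and $\varphi_\fp(\cI)\ne0$. Take $m$ maximal with $\varphi_\fp(\cI)\subseteq\hbar^m\cB_\fp$. Then $\hbar^{-m}\varphi_\fp$ induces a nonzero map of $\cL$-modules $\ov\cI\to\kappa(\fp)$. Hence $0$ is a weight of $\fp$ at $\fp$, contrary to \eqref{pos}.
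\end{proof}

So far nothing prevents $\cJ_\fp$ from being zero. The next lemma converts a failure to lift relations into growth of a module of leading coefficients.

\begin{lemma}\label{bock}
Let $\cM=\bigoplus_{i=1}^r\cA t_i$ be a graded free module, with the $\delta_a$ acting on coefficients and $\fh$ acting through the grading. Let $\cN$ be either $\cB_\fp$ or a finite product of algebras $\cA/\cJ_\fq$. Let $\Phi:\cM\to\cN$ be an $\cA$-linear map commuting with the operators. For $n\ge0$, put
\begin{align*}
M_n&=\text{the image of $\Phi^{-1}(\hbar^n\cN)$ in $\ov\cM$},\\
C_n&=\text{the image of $\hbar^{-n}\bigl(\Phi(\cM)\cap\hbar^n\cN\bigr)$ in $\ov\cN$}.
\end{align*}
Then $M_1=\ker\ov\Phi$ and $C_0=\operatorname{im}\ov\Phi$. Moreover, $\ov{\ker\Phi}=\bigcap_nM_n$, and
\[
M_n/M_{n+1}\cong C_n/C_{n-1}\qquad(n\ge1)
\]
as $\cL$-modules.
\end{lemma}

\begin{proof}
The descriptions of $M_1$ and $C_0$ are immediate. Let $x\in\Phi^{-1}(\hbar^n\cN)$. Consider the two conditions $\ov x\in M_{n+1}$ and $\ov{\hbar^{-n}\Phi(x)}\in C_{n-1}$. Each says that $\Phi(x-\hbar y)\in\hbar^{n+1}\cN$ for some $y\in\cM$. So $\ov x\mapsto\ov{\hbar^{-n}\Phi(x)}$ induces the stated isomorphism.

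The submodules $\Phi^{-1}(\hbar^n\cN)$ are graded, and their intersection is $\ker\Phi$. Each homogeneous component of $\cM$ is finite over the complete ring $k[[\hbar]]$. By Chevalley's lemma, in each degree $\Phi^{-1}(\hbar^n\cN)\subseteq\ker\Phi+\hbar\cM$ for large $n$. This gives the remaining assertion.
\end{proof}

\begin{proposition}\label{poles}
Let $z_1,\dots,z_r$ be units of $\cB_\fp$ which commute with $\varphi_\fp(\cA)$ and are $\fh$-eigenvectors, of degrees $\gamma_i\in X(H)$. Apply Lemma {\rm\ref{bock}} with $\deg t_i=\gamma_i$ and $\Phi(t_i)=z_i$. Let $v$ be the valuation of a height one prime $\fr$ of the normalization of $R/\fp$. Then
\[
v(f)\ge\min_iv(\ov z_i)\qquad\text{for all $n$ and all $f\in C_n$.}
\]
Consequently, the chains $(C_n)$ and $(M_n)$ are eventually constant.
\end{proposition}

\begin{proof}
Each $C_n$ is a finitely generated $\cL$-submodule of $\kappa(\fp)$. Write $v(C_n)$ for the least value of $v$ on it, and suppose that $m:=v(C_n)<v(C_{n-1})$.

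By Seidenberg's theorem \cite{Sei}, derivations of $R/\fp$ preserve its normalization, and hence preserve the valuation ring $\cO_v$. A derivation which does not preserve $\fr$ lowers every nonzero value of $v$ by exactly one. One of $v(C_n)$ and $v(C_{n-1})$ is nonzero, so $\fr$ is stable under $\fd$. Its preimage $\fq$ in $R$ is thus an invariant prime.

The residue field of $\cO_v$ is finite over $\kappa(\fq)$, so $\xi_\fq$ acts on it as zero. Hence there is a scalar $w$ such that $\xi_\fq$ acts on $\fr^j\cO_v/\fr^{j+1}\cO_v$ by $jw$, for all $j\in\mathbb Z$. Let $e>0$ be the least value of $v$ on $\fq/\fp$. Then $ew$ is a weight of $\fq$ at $\fq$, so $w$ is a positive rational number.

There is $s_i\in R_\fq$ such that $\xi_\fq t_i=s_it_i$ and $\xi_\fq\ov z_i=s_i\ov z_i$. The second equation shows that $s_i$ has residue $v(\ov z_i)w$. By Definition \ref{weights}, all weights of $\ov\cM$ at $\fq$ are therefore at least $v(C_0)w$. On the other hand, $C_n/C_{n-1}$ maps nontrivially to $\fr^m\cO_v/\fr^{m+1}\cO_v$, so it has the weight $mw<v(C_0)w$. This is impossible, since $C_n/C_{n-1}$ is a subquotient of $\ov\cM$.

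The inequality follows. It places all the $C_n$ in one fractional ideal of the normalization, and that is a finitely generated $R$-module.
\end{proof}

\begin{theorem}\label{Hprimes}
Let $R$ be a Poisson cone whose invariant primes are attracting, and let $\cA$ be any quantization of $R$.

{\rm(a)} The map $\fp\mapsto J_\fp$ is an isomorphism from the poset of invariant primes of $R$ onto the poset of $H$-primes of $A$.

{\rm(b)} The radical of $\ov\cJ_\fp$ is $\fp$, and $A/J_\fp$ is a domain of GK-dimension $\dim R/\fp$.

{\rm(c)} If $R/\fp$ is normal, then $\ov\cJ_\fp=\fp$. Thus $\cA/\cJ_\fp$ is a quantization of $R/\fp$.
\end{theorem}

\begin{proof}
Use Proposition \ref{poles} with $r=1$ and $z_1=1$. Then $M_1=\fp$, $C_0=R/\fp$, and $\ov\cJ_\fp=M_n$ for large $n$. Each $M_j/M_{j+1}$ is killed by $\fp$, so $\fp^n\subseteq\ov\cJ_\fp\subseteq\fp$. If $R/\fp$ is normal, then all the $C_j$ equal $C_0$, which proves (c).

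The ring $k[[\hbar^{1/m}]]\otimes_{k[[\hbar]]}\cB_\fp$ is torsionfree and separated with respect to $\hbar^{1/m}$, and its reduction is a field. It is therefore a domain. Inverting $\hbar$ and taking the union over $m$ shows that $A/J_\fp$ is a domain. This completes (b).

By (b) and Lemma \ref{incl}, $J_\fp\subseteq J_\fq$ if and only if $\fp\subseteq\fq$. It remains to show that any $H$-prime $J$ of $A$ is some $J_\fp$. Put $\cI=J\cap\cA$, and choose a prime $\fp$ minimal over $\ov\cI$ with $\dim R/\fp=\dim R/\ov\cI$. Then $\cI\subseteq\cJ_\fp$ by Lemma \ref{incl}. The prime noetherian algebra $A_F/F\cI$ has the same finite GK-dimension as its factor $A_F/F\cJ_\fp$. Hence $\cI=\cJ_\fp$.

Let $D_\fp=\Fract(\cA/\cJ_\fp)$, a subring of $\cB_\fp[\hbar^{-1}]$. By the second paragraph, $\K\otimes_FD_\fp$ is a domain. It is a union of finite extensions of $D_\fp$, so it is a division ring. Thus every nonzero ideal of $A/J_\fp$ meets $\cA/\cJ_\fp$ nontrivially, and $J=J_\fp$.
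\end{proof}

\begin{example}\label{weyl}
The attracting condition cannot be dropped. Let $R=k[x,y,z]$, with $\{x,y\}=xy$ and $z$ Poisson central, and give $x$, $y$, $z$ the degrees $(1,0)$, $(0,1)$, $(1,1)$. The invariant primes are the eight ideals generated by subsets of $\{x,y,z\}$, and Assumptions \ref{ass}(2),(3) hold. Quantize by keeping $z$ central and imposing
\[
xy=qyx+\hbar^2z,\qquad q=1+\hbar .
\]
There are four $H$-primes containing $z$, as in the quantum plane. Inverting $z$ gives a quantized Weyl algebra over $\K[z^{\pm1}]$, whose graded primes are $0$ and $\langle xy-yx\rangle$. So $A$ has only six $H$-primes.
\end{example}

\section{Centers of strata}

From here through Section \ref{secglue}, $R$ satisfies all of Assumptions \ref{ass} and $\cA$ is a quantization of $R$. We compute the algebras and maps which occur in the Brown--Goodearl conjecture.

\begin{subsec}\label{recall}
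The algebra $A$ is noetherian and has finitely many $H$-primes. It satisfies the Nullstellensatz, being affine over an uncountable field. Thus \cite[Assumptions 3.1]{BG15} hold.

Let $A_\fp$ be the localization of $A/J_\fp$ at its nonzero homogeneous elements, and let $Z_\fp$ be its center. Let $\spec_\fp A$ be the set of primes whose largest graded subideal is $J_\fp$. By the Stratification Theorem (\cite[Theorems II.2.13, II.8.4]{BG02}, \cite[Theorem 3.2]{BG15}), there is a homeomorphism $P\mapsto P^*$ from $\spec_\fp A$ to $\spec Z_\fp$, with
\[
P/J_\fp=P^*A_\fp\cap(A/J_\fp).
\]
The primitive ideals in $\spec_\fp A$ correspond to the maximal ideals of $Z_\fp$.

For $\fp\subset\fq$, let $\pi:A/J_\fp\to A/J_\fq$ be the quotient map. Following \cite[Definition 3.8, Lemma 3.10]{BG15}, let $Z_{\fp\fq}$ be the algebra of those $z\in Z_\fp$ such that $zc\in A/J_\fp$ for some homogeneous $c\in A/J_\fp$ with $\pi(c)\ne0$. There is a homomorphism
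\[
f_{\fp\fq}:Z_{\fp\fq}\longrightarrow Z_\fq,\qquad f_{\fp\fq}(z)=\pi(zc)\pi(c)^{-1}.
\]
By \cite[Proposition 4.1]{BG15} and its proof, the Brown--Goodearl conjecture, for $\spec A$ and equally for $\prim A$, is the assertion
\begin{equation}\label{BG}
P\subseteq Q\iff f_{\fp\fq}(P^*\cap Z_{\fp\fq})\subseteq Q^*
\end{equation}
for all $P\in\spec_\fp A$ and $Q\in\spec_\fq A$. The forward implication always holds.
\end{subsec}

\begin{definition}
Let $\Gamma_\fp\subseteq X(H)$ be the group of degrees of the nonzero homogeneous Casimirs in $\kappa(\fp)$. By Observation \ref{finite}, a Casimir of given degree is unique up to a scalar. It spans an $\cL$-submodule of $\kappa(\fp)$, so its zeros and poles lie on invariant divisors of $\spec R/\fp$.

For $\fp\subset\fq$, let $\Sigma_{\fp\fq}\subseteq\Gamma_\fp$ be the monoid of degrees of those Casimirs which are regular at $\fq$, and put $\Sigma^0_{\fp\fq}=\Sigma_{\fp\fq}\cap-\Sigma_{\fp\fq}$. Since $R/\fp$ is normal, $\Sigma_{\fp\fq}$ is defined by finitely many linear inequalities, one for each invariant prime divisor through $\fq$.
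\end{definition}

In view of Theorem \ref{Hprimes}(c), we regard $\cA/\cJ_\fp$ as a subring of $\cB_\fp$ with
\begin{equation}\label{sat}
(\cA/\cJ_\fp)[\hbar^{-1}]\cap\cB_\fp=\cA/\cJ_\fp .
\end{equation}

\begin{lemma}
There is a subgroup $\Gamma'_\fp$ of $\Gamma_\fp$ such that $Z_\fp=\bigoplus_{\gamma\in\Gamma'_\fp}\K z_\gamma$. The $z_\gamma$ can be chosen to be units of $\cB_\fp$ with $z_\gamma z_{\gamma'}=z_{\gamma+\gamma'}$, and then $\ov z_\gamma$ is a Casimir of degree $\gamma$.
\end{lemma}

\begin{proof}
The algebra $Z_\fp$ is graded, and it lies in the center $\K\otimes_FZ(D_\fp)$ of $\K\otimes_FD_\fp$. So its component of degree $\gamma$ lies in the span of the $\fh$-eigenvectors of degree $\gamma$ in $Z(D_\fp)$. Conversely, such an eigenvector has a nonzero graded ideal of denominators, so it belongs to $Z_\fp$.

After multiplication by a power of $\hbar$, such an eigenvector is a unit of $\cB_\fp$. It is killed by all the $\delta_a$, so its reduction is a Casimir of degree $\gamma$. If $\gamma=0$, the reduction lies in $k$. Subtracting it and repeating shows that the eigenvector lies in $F$. Thus the nonzero components of $Z_\fp$ are one-dimensional, and their degrees form a subgroup of $\Gamma_\fp$. Choose the $z_\gamma$ on a basis of this subgroup and extend multiplicatively.
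\end{proof}

\begin{lemma}\label{regular}
Let $\gamma\in\Gamma'_\fp$, and let $\fr\supseteq\fp$ be any prime of $R$ at which $\ov z_\gamma$ is regular. There are homogeneous elements $a,b\in\cA/\cJ_\fp$ with $az_\gamma=b$ and $\ov a\notin\fr/\fp$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{poles} to the pair $1$, $z_\gamma$. By normality, $(C_n)_\fr=(R/\fp)_\fr$ for all $n$. Since $(M_n)$ is eventually constant, Lemma \ref{bock} shows that $\ov{\ker\Phi}$ and $\ker\ov\Phi$ agree at $\fr$. The latter contains a relation in which the coefficient of $\ov z_\gamma$ lies outside $\fr$. Hence so does the former, and we take a suitable homogeneous component of a lift.
\end{proof}

\begin{proposition}\label{ZJK}
Let $\fp\subset\fq$ be invariant primes. Then $Z_{\fp\fq}$ is the affine algebra spanned by the $z_\gamma$ with $\gamma\in\Gamma'_\fp\cap\Sigma_{\fp\fq}$. For such $\gamma$, we have $f_{\fp\fq}(z_\gamma)=0$ unless $\gamma\in\Sigma^0_{\fp\fq}$. If $\gamma\in\Sigma^0_{\fp\fq}$, then $f_{\fp\fq}(z_\gamma)$ is a unit of $\cB_\fq$ of degree $\gamma$, whose reduction is the value of $\ov z_\gamma$ at $\fq$.
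\end{proposition}

\begin{proof}
The algebra $Z_{\fp\fq}$ is graded. If $\gamma\in\Gamma'_\fp\cap\Sigma_{\fp\fq}$, then $z_\gamma\in Z_{\fp\fq}$ by Lemma \ref{regular}. With $a$, $b$ as in that lemma, $f_{\fp\fq}(z_\gamma)=\pi(b)\pi(a)^{-1}$ lies in $\cB_\fq$ and reduces to the value of $\ov z_\gamma$ at $\fq$.

Conversely, let $z_\gamma\in Z_{\fp\fq}$, and put
\[
\cI=\{a\in\cA\mid \varphi_\fp(a)z_\gamma\in(\cA/\cJ_\fp)[\hbar^{-1}]\}.
\]
This is a graded saturated ideal, and $\K\cI$ is the ideal of denominators of $z_\gamma$ in $A$. Hence $\cI\not\subseteq\cJ_\fq$, and $\ov\cI\not\subseteq\fq$ by Lemma \ref{incl}. By \eqref{sat}, $\ov\cI\,\ov z_\gamma\subseteq R/\fp$. Therefore $\gamma\in\Sigma_{\fp\fq}$. Gordan's lemma now shows that $Z_{\fp\fq}$ is affine.

Finally, suppose that $f_{\fp\fq}(z_\gamma)\neq0$. Then $\pi(b)\ne0$ and $bz_{-\gamma}=a$, so $z_{-\gamma}\in Z_{\fp\fq}$. Thus $\gamma\in\Sigma^0_{\fp\fq}$.
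\end{proof}

\section{Residues}

The aim of this section is Proposition \ref{key}, which restricts the linear relations among the $z_\gamma$ over $A/J_\fp$. We first determine the geometry of the boundary of an invariant subvariety. Subvarieties are taken to be irreducible. If $Y$ is an invariant subvariety of $\spec R$, then $\partial Y$ denotes the reduced union of its invariant prime divisors, and $I_{\partial Y}\subseteq\cO_Y$ is the ideal of $\partial Y$.

\begin{lemma}\label{form}
Each invariant subvariety $Y$ carries a nonzero $\fd$-invariant rational form $\Omega_Y$ of top degree, unique up to a scalar. The canonical sheaf is $\omega_Y=I_{\partial Y}\,\Omega_Y$. The Poincar\'e residue of $\Omega_Y$ along a component $D$ of $\partial Y$ is a nonzero multiple of $\Omega_D$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the Poisson bivector of $Y$, of generic rank $2r$. By Assumption \ref{ass}(2), there are $\theta_j\in\fh$ such that $\Pi^r\wedge\theta_1\wedge\dots\wedge\theta_s$ is nonzero and of top degree. This polyvector is invariant. Indeed, $\fd$ preserves $\Pi$, the bracket of an element of $\fd$ with $\theta_j$ is Hamiltonian, and $\Pi^r\wedge X=0$ for Hamiltonian $X$. Let $\Omega_Y$ be the dual form. Uniqueness follows from Observation \ref{finite}.

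Let $D$ be a prime divisor of $Y$, and let $m$ be the order of $\Omega_Y$ along $D$. If $D$ is not invariant, some element of $\fd$ is transverse to $D$, and invariance of $\Omega_Y$ forces $m=0$.

Suppose that $D$ is invariant. Write the anchor of its attracting element as $X=\sum r_i\delta_i$, with $\delta_i\in\fd$, and put $g=\sum\delta_i(r_i)$. Then $L_X\Omega_Y=g\Omega_Y$. The same formula holds for $\Omega_D$, and $X$ is zero on $D$, so $g|_D=0$. Let $w>0$ be the eigenvalue of $X$ on the conormal line of $D$ in $Y$. In local coordinates at the generic point of $D$, write $\Omega_Y=ut^m\,dt\wedge dy_2\wedge\dots\wedge dy_d$, with $t$ a uniformizer and $u$ a unit. Since $X(u)$ and the $X(y_j)$ are divisible by $t$, we find that $g|_D=(m+1)w$. Hence $m=-1$.

This proves the formula for $\omega_Y$. The residue along $D$ is nonzero and invariant, so it is a multiple of $\Omega_D$.
\end{proof}

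\begin{lemma}\label{thin}
The scheme $\partial Y$ is Cohen--Macaulay. Let $E\subseteq\partial Y$ be an invariant subvariety of codimension $2$ in $Y$. Then $E$ lies on exactly two components $D_1$, $D_2$ of $\partial Y$, and
\[
(\cO_{D_1,E}\times\cO_{D_2,E})/\cO_{\partial Y,E}\cong k(E).
\]
\end{lemma}

\begin{proof}
Both $\cO_Y$ and $I_{\partial Y}\cong\omega_Y$ are maximal Cohen--Macaulay, so $\partial Y$ is Cohen--Macaulay. Its dualizing sheaf is
\[
\Ext^1(\cO_{\partial Y},\omega_Y)=\cO_Y\Omega_Y/I_{\partial Y}\Omega_Y .
\]
Thus $\partial Y$ is Gorenstein, and the generator of its dualizing sheaf restricts to a nonzero multiple of $\Omega_D$ on each component $D$.

Let $D_1,\dots,D_r$ be the components through $E$, and put $\cO=\cO_{\partial Y,E}$. Its normalization $\widetilde\cO$ is the product of the discrete valuation rings $\cO_{D_i,E}$, each with residue field $k(E)$. Let $\fm_i$ be their maximal ideals. The sections of the dualizing module of $\cO$ which are supported on $D_i$ form $\omega_{D_i,E}$, and this is $\fm_i\Omega_{D_i}$ by Lemma \ref{form}. So the conductor of $\cO$ is $\prod\fm_i$. It has colength $r$ in $\widetilde\cO$ and colength $1$ in $\cO$. For a one-dimensional Gorenstein ring, the first colength is twice the second. Hence $r=2$, and the displayed isomorphism follows.
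\end{proof}

\begin{definition}
Fix invariant subvarieties $Y'\subseteq Y$. A \emph{flag} is a chain
\[
Y=Y_0\supset Y_1\supset\dots\supset Y_c\supseteq Y'
\]
of invariant subvarieties, with $Y_i$ of codimension $i$ in $Y$, which cannot be extended to a longer such chain. Two flags of the same length $c$ are \emph{adjacent} if they differ in just one term $Y_i$, with $0<i<c$.

Any sheaf $\cF$ of abelian groups on $Y$ has a Cousin complex, functorial in $\cF$, whose $i$th term is $\bigoplus_{\operatorname{codim}y=i}H^i_y(\cF)$; see \cite[Chapter IV]{RD}. Composing the components of its differential along a flag gives a map
\[
\res:\cF_\eta\longrightarrow H^c_{Y_c}(\cF).
\]
Here $\eta$ is the generic point of $Y$, and a subvariety in a subscript stands for its generic point. Call $f\in\cF_\eta$ \emph{admissible} if it comes from $\cF_y$ for every non-invariant point $y$ of codimension one.
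\end{definition}

\begin{lemma}\label{recip}
{\rm(a)} All flags have the same last term. If $f$ is admissible, then $\res f$ is independent of the flag up to sign.

{\rm(b)} Take $\cF=I_{\partial Y}$, and let $a\in\cO(Y)$. If $\res a=0$, then $a$ vanishes on $Y'$.
\end{lemma}

\begin{proof}
(a) We show by induction on $\dim Y$ that any two flags are joined by a sequence of adjacent flags. If they have the same term $Y_1$, apply the inductive hypothesis to $Y_1$. The local ring of $\partial Y$ at $Y'$ is Cohen--Macaulay, hence connected in codimension one \cite{Har}. It thus suffices to join some flag through $D_1$ to some flag through $D_2$, when $D_1\cap D_2$ has a component $E\supseteq Y'$ of codimension $2$ in $Y$. Such an $E$ is invariant, and any flag in $E$ extends to two adjacent flags of the required kind.

Let $f$ be admissible, and let $f_i\in H^i_{Y_i}(\cF)$ be its successive images along a flag. We claim that the differential of $f_i$ has zero component at each non-invariant prime divisor $E$ of $Y_i$. For $i=0$ this is admissibility. For $i>0$, apply the square of the differential to $f_{i-1}$ and take the component at $E$. This is a sum over the prime divisors of $Y_{i-1}$ which contain $E$. The non-invariant ones contribute zero by induction. The only invariant one is $Y_i$, since a component of the intersection of two invariant divisors is invariant. This proves the claim.

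Now take the component at $Y_{i+1}$ instead of $E$. By the claim and Lemma \ref{thin}, only two terms remain. So $\res f$ changes sign between adjacent flags.

(b) Identify $I_{\partial Y}$ with $\omega_Y$, so that $a$ becomes $a\Omega_Y$. The Cousin complex of $\omega_Y$ is the residual complex of $Y$. Its subcomplex annihilated by the ideal of $Y_1$ is, up to a shift, the residual complex of $Y_1$ \cite[Chapter VI]{RD}. The image of $a\Omega_Y$ in $H^1_{Y_1}(\omega_Y)$ lies in this subcomplex, where it is the Poincar\'e residue, a nonzero multiple of $a|_{Y_1}\Omega_{Y_1}$. By induction, $\res a$ is a nonzero multiple of $a|_{Y_c}\Omega_{Y_c}$.
\end{proof}

\begin{lemma}\label{flatW}
Suppose that $R$ is a domain, and let $Y=\spec R$. Let $\cW=\bigcap_D\cJ_D$, where $D$ runs over the components of $\partial Y$ and $\cJ_D$ is the ideal attached to the prime of $D$. Then $\ov\cW=I_{\partial Y}$.
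\end{lemma}

\begin{proof}
Apply Lemma \ref{bock} to the map $\cA\to\prod_D\cA/\cJ_D$. By Theorem \ref{Hprimes}(c), $\ov\cN=\prod_D\cO(D)$. Also $M_1=I_{\partial Y}$ and $C_0=\cO(\partial Y)$. We must show that all the $C_n$ equal $C_0$.

The module $\ov\cN/C_0$ is supported on the pairwise intersections of the components. Since $\partial Y$ is Cohen--Macaulay, this module has positive depth at all points of codimension $\ge2$ in $\partial Y$. Its associated primes are therefore primes $\fq$ of subvarieties $E$ as in Lemma \ref{thin}. Its localization at such a $\fq$ is $\kappa(\fq)$.

Suppose that $n$ is least with $C_n\ne C_0$. Then $C_n/C_0$ has weight $0$ at one of these primes $\fq$. But $C_n/C_0\cong M_n/M_{n+1}$ is a subquotient of $I_{\partial Y}\subseteq\fq$. This contradicts \eqref{pos}.
\end{proof}

\begin{proposition}\label{key}
Let $\fp\subset\fq$ be invariant primes. Then, inside $A_\fp$,
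\[
(A/J_\fp)\ \cap\sum_{\gamma\in\Gamma'_\fp\setminus\Sigma_{\fp\fq}}(A/J_\fp)\,z_{-\gamma}\ \subseteq\ J_\fq/J_\fp .
\]
\end{proposition}

\begin{proof}
By Theorem \ref{Hprimes}(c), we may assume that $\fp=0$. Put $Y=\spec R$ and $Y'=V(\fq)$. The intersection in question is the $\K$-span of a graded saturated ideal $\cI$ of $\cA$. By Lemma \ref{incl}, it suffices to show that $\ov a\in\fq$ for each $a\in\cI$. Write
\begin{equation}\label{rel}
\hbar^Na=\sum_{\gamma\notin\Sigma_{\fp\fq}}a_\gamma z_{-\gamma},\qquad a_\gamma\in\cA .
\end{equation}

Ore localization of $\cW/\hbar^n\cW$ gives a sheaf $\cW_n$ on $Y$. Its stalk at $y$ is an ideal of $\cA_{n,y}$, and is the whole ring if $y\notin\partial Y$. In particular, its generic stalk is $B_n$. If $D$ is a component of $\partial Y$, the stalk at $D$ contains the image of $\cJ_D$, since each of the other ideals $\cJ_{D'}$ contains an element invertible there.

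By Lemma \ref{flatW}, $\cW_1=I_{\partial Y}$, and there are exact sequences
\[
0\longrightarrow\cW_1\xrightarrow{\ \hbar^n\ }\cW_{n+1}\longrightarrow\cW_n\longrightarrow0 .
\]
Let $Y_c$ be the last term of the flags. Since $\cW_1$ is maximal Cohen--Macaulay, $H^{c-1}_{Y_c}(\cW_n)=0$ for all $n$. Therefore
\begin{equation}\label{inj}
\hbar^N:H^c_{Y_c}(\cW_1)\longrightarrow H^c_{Y_c}(\cW_{N+1})\quad\text{is injective.}
\end{equation}

Read \eqref{rel} in the generic stalk of $\cW_{N+1}$. The function $\ov z_{-\gamma}$ is a unit along each non-invariant prime divisor, so $a_\gamma z_{-\gamma}$ is admissible by Lemma \ref{regular}. Since $\gamma\notin\Sigma_{\fp\fq}$, the function $\ov z_{-\gamma}$ vanishes along some invariant prime divisor $D\supseteq Y'$. By Lemma \ref{regular} and Proposition \ref{ZJK}, $z_{-\gamma}=u^{-1}b$, where $u\in\cA$ is invertible at $D$ and $b\in\cJ_D$. So $a_\gamma z_{-\gamma}$ comes from the stalk of $\cW_{N+1}$ at $D$.

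It follows that $\res(a_\gamma z_{-\gamma})=0$ for a flag with $Y_1=D$. By Lemma \ref{recip}(a), the same holds for every flag. Summing over $\gamma$ gives $\res(\hbar^Na)=0$. By \eqref{inj}, $\res\ov a=0$ in $H^c_{Y_c}(\cW_1)$, and Lemma \ref{recip}(b) yields $\ov a\in\fq$.
\end{proof}

\section{Inclusions between strata}\label{secglue}

We now deduce the gluing formula and compare it with its Poisson counterpart.

\begin{theorem}\label{glue}
Let $R$ be a Poisson cone satisfying Assumptions {\rm\ref{ass}}, and let $\cA$ be any quantization of $R$. Then the Brown--Goodearl conjecture holds for $\spec A$ and for $\prim A$. That is, \eqref{BG} holds for all invariant primes $\fp\subset\fq$, with $Z_{\fp\fq}$ and $f_{\fp\fq}$ the affine monoid algebras and monomial maps of Proposition {\rm\ref{ZJK}}.
\end{theorem}

\begin{proof}
Write $S=A/J_\fp$, $f=f_{\fp\fq}$, $\Sigma=\Gamma'_\fp\cap\Sigma_{\fp\fq}$ and $\Sigma^0=\Sigma\cap-\Sigma$. Consider the $S$-submodules
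\[
V=SZ_{\fp\fq},\qquad U=\sum_{\gamma\in\Gamma'_\fp\setminus\Sigma}Sz_{-\gamma}
\]
of $A_\fp$.

Let $x=\sum s_iz_i\in V$, with $s_i\in S$ and $z_i\in Z_{\fp\fq}$. Choose a homogeneous $c\in S$ with $\pi(c)\ne0$ and all $cz_i\in S$. Then $\pi(cx)=\pi(c)\sum\pi(s_i)f(z_i)$. So the rule $x\mapsto\sum\pi(s_i)f(z_i)$ is a well defined linear map $V\to A_\fq$. If $x\in V\cap U$, then $cx\in S\cap U$, and $\pi(cx)=0$ by Proposition \ref{key}. The map therefore extends to a $\K$-linear map $\psi:A_\fp\to A_\fq$ with $\psi(U)=0$.

Suppose that $f(P^*\cap Z_{\fp\fq})\subseteq Q^*$, and let $a\in P/J_\fp$, with homogeneous components $a_\chi\in S$. Fix $\chi\in X(H)$. Multiplication identifies $\bigoplus_{\gamma\in\Gamma'_\fp}(A_\fp)_{\chi+\gamma}$ with $(A_\fp)_\chi\otimes Z_\fp$. Since $a\in P^*A_\fp$, it follows that
\[
\sum_{\gamma\in\Gamma'_\fp}a_{\chi+\gamma}z_{-\gamma}\otimes z_\gamma\ \in\ (A_\fp)_\chi\otimes P^* .
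\]
Apply $\psi\otimes1$. The terms with $\gamma\notin\Sigma$ disappear, so
\[
\sum_{\gamma\in\Sigma}\psi(a_{\chi+\gamma}z_{-\gamma})\otimes z_\gamma\ \in\ A_\fq\otimes(P^*\cap Z_{\fp\fq}).
\]
Now apply $1\otimes f$ and multiply. By Proposition \ref{ZJK}, the terms with $\gamma\notin\Sigma^0$ disappear. For $\gamma\in\Sigma^0$ we have $\psi(a_{\chi+\gamma}z_{-\gamma})f(z_\gamma)=\pi(a_{\chi+\gamma})$. Hence
\[
\sum_{\gamma\in\Sigma^0}\pi(a_{\chi+\gamma})\ \in\ Q^*A_\fq\cap(A/J_\fq)=Q/J_\fq .
\]
Summing over representatives $\chi$ of $X(H)/\Sigma^0$ gives $\pi(a)\in Q/J_\fq$. Thus $P\subseteq Q$.
\end{proof}

\begin{obs}\label{poisson}
The same formula describes the Poisson prime spectrum of $R_\K=\K\otimes R$. An invariant prime of $R_\K$ lies over an invariant prime $\fp$ of $R$, so it equals $\fp R_\K$ by the argument of Observation \ref{finite}. By \cite[\S4]{Good06}, the corresponding stratum of $\Pspec R_\K$ is the spectrum of the algebra $\K[\Gamma_\fp]$ spanned by the homogeneous Casimirs, via extension and contraction. Its maximal members are its Poisson primitive ideals.

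The analog of Proposition \ref{key} holds for $R/\fp$ and the Casimirs with degrees in $\Gamma_\fp$: use the last two paragraphs of its proof with the sheaf $I_{\partial Y}$ and $N=0$. The proof of Theorem \ref{glue} then applies unchanged. So \eqref{BG} holds for Poisson primes, with $Z_{\fp\fq}$ replaced by $\K[\Sigma_{\fp\fq}]$ and $f_{\fp\fq}$ replaced by evaluation at $\fq$.
\end{obs}

\begin{definition}
Suppose that all Casimirs lift, meaning that $\Gamma'_\fp=\Gamma_\fp$ for every $\fp$. Write $z^\fp_\gamma$ for the chosen basis of $Z_\fp$. By Proposition \ref{ZJK}, there are homomorphisms $\lambda_{\fp\fq}:\Sigma^0_{\fp\fq}\to k[[\hbar]]^\times$ with
\[
f_{\fp\fq}(z^\fp_\gamma)=\lambda_{\fp\fq}(\gamma)\,z^\fq_\gamma .
\]
Let $O(R)$ be the cokernel of the map of finite dimensional spaces
\[
\bigoplus_\fp\Hom(\Gamma_\fp,\QQ)\longrightarrow\bigoplus_{\fp\subset\fq}\Hom(\Sigma^0_{\fp\fq},\QQ),\qquad(u_\fp)\longmapsto(u_\fp-u_\fq).
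\]
The family $\bigl(\log(\lambda_{\fp\fq}/\ov\lambda_{\fp\fq})\bigr)$ defines a class $o(\cA)\in O(R)\otimes_\QQ\hbar k[[\hbar]]$. This class does not depend on the choice of the $z^\fp_\gamma$.
\end{definition}

\begin{theorem}\label{homeo}
Impose Assumptions {\rm\ref{ass}}. If all Casimirs lift and $o(\cA)=0$, then there is an $H$-equivariant homeomorphism $\spec A\to\Pspec R_\K$ which carries $\prim A$ onto $\Pprim R_\K$.
\end{theorem}

\begin{proof}
Rescale the $z^\fp_\gamma$ by characters $\Gamma_\fp\to1+\hbar k[[\hbar]]$ so that $\lambda_{\fp\fq}=\ov\lambda_{\fp\fq}$ for all $\fp\subset\fq$. Define equivariant isomorphisms $Z_\fp\to\K[\Gamma_\fp]$ by $z^\fp_\gamma\mapsto\ov z^\fp_\gamma$. By Proposition \ref{ZJK}, these carry $Z_{\fp\fq}$ to $\K[\Sigma_{\fp\fq}]$ and $f_{\fp\fq}$ to evaluation at $\fq$.

By Theorem \ref{glue} and Observation \ref{poisson}, the resulting bijection of spectra is an order isomorphism. In both spaces the closed sets are the finite unions of closures of points, so it is a homeomorphism. It matches the maximal members of corresponding strata.
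\end{proof}

\begin{remark}
Some condition on $\cA$ is unavoidable in Theorem \ref{homeo}. The algebra $k[x,y]$, with the zero bracket and the standard rank two torus, satisfies Assumptions \ref{ass}. Its quantization $xy=(1+\hbar^2)yx$ is a generic quantum plane. The zero ideal is locally closed in the spectrum of that algebra, but not in $\spec\K[x,y]$.
\end{remark}

\section{Flag varieties and Schubert cells}

We finish by checking Assumptions \ref{ass} in several families. In each case, Theorems \ref{Hprimes} and \ref{glue} then apply to all quantizations. The assumptions depend only on $R$ and on the $R$-module of derivations generated by $\fd$. They are therefore unaffected by adding an element of $\bigwedge^2\fh$ to the Poisson bivector, so the multiparameter versions of the examples are included.

\begin{subsec}
Let $G$ be a simply connected semisimple group, with opposite Borel subgroups $B^\pm$ and maximal torus $T=B^+\cap B^-$. Choose root vectors with $(e_\alpha,e_{-\alpha})=1$ for the Killing form. For a regular dominant weight $\lambda$, let $R=\bigoplus_{n\ge0}V(n\lambda)$ be the homogeneous coordinate ring of the flag variety $X\subseteq\mathbb P(V(\lambda)^*)$. Take $H=T\times k^\times$ and the standard bracket
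\[
\{f,g\}=\sum_{\alpha>0}\bigl((e_{-\alpha}f)(e_\alpha g)-(e_\alpha f)(e_{-\alpha}g)\bigr).
\]

For $w$ in the Weyl group, let $p_w\in V(\lambda)$ have weight $w\lambda$. Let $x_w\in X$ be the $T$-fixed point at which $p_w\ne0$, and put $C^\pm_w=B^\pm x_w$. These cells are Poisson subvarieties, and $C^-_w$ meets $C^+_u$ transversally.

We use two known facts. The nonempty intersections $C^-_w\cap C^+_u$ are the $T$-orbits of symplectic leaves of $X$ \cite{GY}. Their closures, the Richardson varieties, are normal and Cohen--Macaulay, and so are the affine cones over them \cite{BL, KLS}.
\end{subsec}

\begin{proposition}\label{flag}
Assumptions {\rm\ref{ass}} hold for $R$. They also hold for the coordinate ring of each Schubert cell $C^+_u$, with the torus $T$.
\end{proposition}

\begin{proof}
The facts just quoted identify the invariant primes and give (2) and (3). The vertex of the cone is attracting, by the Euler derivation. We construct attracting fields for the other primes.

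Let $\theta_w\in\fh$ act on $V(n\lambda)_\nu$ by $n(\lambda,\lambda)-(w\lambda,\nu)$. The split Casimir operator acts by $n(\lambda,\lambda)$ on the Cartan component of $V(\lambda)\otimes V(n\lambda)$. Hence, for $g\in R$,
\[
\sum_{\alpha>0}\bigl((e_{-\alpha}p_w)(e_\alpha g)+(e_\alpha p_w)(e_{-\alpha}g)\bigr)=p_w\,\theta_w(g).
\]
It follows that the derivations
\[
\xi^\pm_w:=\sum_{\alpha>0}\frac{e_{\mp\alpha}p_w}{p_w}\,e_{\pm\alpha}=\tfrac12\bigl(\theta_w\pm p_w^{-1}\{p_w,-\}\bigr)
\]
are anchors of elements of $\cL[p_w^{-1}]$. They are $H$-invariant, so they descend to $X$, and their conormal eigenvalues can be computed there.

The function $p_w$ has no zeros on $C^-_w$. For $\alpha>0$, the $B^-$-submodule generated by $e_{-\alpha}p_w$ does not contain the weight $w\lambda$, so $e_{-\alpha}p_w$ vanishes on $C^-_w$. Thus $\xi^+_w$ vanishes along $C^-_w$.

The conormal space of $C^-_w$ at $x_w$ has a basis given by the differentials of the functions $e_{-\alpha}p_w/p_w$, for those $\alpha>0$ with $(w\lambda,\alpha)>0$. For these $\alpha$ we have $e_\alpha e_{-\alpha}p_w=(w\lambda,\alpha)p_w$. So $\xi^+_w$ is diagonal in this basis, with eigenvalues $(w\lambda,\alpha)>0$. The coefficients of its characteristic polynomial on the conormal bundle are $T$-invariant regular functions on $C^-_w$, hence constant. The eigenvalues are therefore positive all along $C^-_w$. Symmetrically, $\xi^-_u$ vanishes along $C^+_u$ with positive conormal eigenvalues.

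Let $I_1$ and $I_2$ be the ideals of $C^-_w$ and $C^+_u$ at the generic point of their intersection. The $e_\alpha$ with $\alpha>0$ preserve $I_2$, so $\xi^+_w(I_2)\subseteq I_1I_2$. Likewise $\xi^-_u(I_1)\subseteq I_1I_2$. By transversality, $\xi^+_w+\xi^-_u$ is attracting along $C^-_w\cap C^+_u$. This proves (1) for $R$.

On the cone over $C^+_u$ we have $\xi^-_u=0$, so $p_u^{-1}\{p_u,-\}=\theta_u$ there. Put $g=p_w/p_u\in\cO(C^+_u)$. Then
\[
2\xi^+_w=g^{-1}\{g,-\}+\theta_w+\theta_u
\]
on $C^+_u$, where $\theta_w$ and $\theta_u$ act through the Lie algebra of $T$. This field is attracting along $C^-_w\cap C^+_u$ inside $C^+_u$, which proves (1) for the cell.
\end{proof}

\begin{example}
The space of $m\times n$ matrices, with its standard bracket and torus action, is a Schubert cell \cite{BGY}. The algebra of quantum matrices with $q=1+\hbar$ is one of its quantizations. If $k=\ov\QQ$, there is an isomorphism $\K\to\mathbb C$ sending $1+\hbar$ to any prescribed transcendental number. So Theorem \ref{glue} includes the Brown--Goodearl conjecture for $\cO_q(M_{m,n}(\mathbb C))$, for all $m$, $n$ and all transcendental $q$.
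\end{example}

\begin{example}
Let $R$ be the coordinate ring of a normal affine toric variety with a fixed point, let $H$ be its torus, and take any $H$-invariant bracket. The invariant subvarieties are the orbit closures, which are normal and Cohen--Macaulay. A cocharacter in the relative interior of a cone is attracting along the corresponding orbit. So Assumptions \ref{ass} hold.
\end{example}

\begin{example}
Let $R=k[x,y,z]$ with $H=k^\times$, and take the Jacobian bracket of a smooth cubic form $g$. Away from the origin, the Hamiltonian fields span the tangent spaces of the level sets of $g$. Hence the invariant primes are $0$, $\langle g\rangle$ and $\langle x,y,z\rangle$, and (2) and (3) hold.

At the generic point of $V(g)$, the Euler field agrees with a combination of Hamiltonian fields. Their difference $\xi$ vanishes along $V(g)$ and satisfies $\xi(g)=3g$. So (1) holds as well. The quantizations here include the three-dimensional Sklyanin algebras with formal parameter, for which the torus has rank one.
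\end{example}

\end{document}
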